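# Positively curved $n$-manifolds whose isometry group has dimension at least $n/7$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For large $n$, a closed orientable positively curved $n$-manifold whose isometry group has dimension at least $n/7$ has the rational cohomology ring of $S^n$, $\mathbb{CP}^{n/2}$ or $\mathbb{HP}^{n/4}$. In particular, this holds in cohomogeneity at most $6n/7$. The previous thresholds, due to Wilking, were dimension $2n-6$ and cohomogeneity about $\sqrt{n/18}$. For semisimple groups, we show that rank $10\log_2(n+1)+20$ suffices.

## 1. Introduction

Manifolds are closed throughout. "Positively curved" means connected, with positive sectional curvature.

Grove's symmetry program asks how much symmetry forces a positively curved manifold $M^n$ to resemble a rank one symmetric space [Gr]. The three usual measures are the dimension, the rank and the cohomogeneity of the isometry group. For simply connected $M$, the best known general results are due to Wilking.

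* If $\dim \operatorname{Iso}(M)\ge 2n-6$, then $M$ is homogeneous or tangentially homotopy equivalent to a rank one symmetric space [W2].
* If the cohomogeneity is $c\ge1$ and $n\ge 18(c+1)^2$, then $M$ is tangentially homotopy equivalent to such a space [W2].
* Rank at least $n/4+1$ gives a homotopy classification for $n\ge10$. Rank at least $n/6+1$ gives, for $n\ge6000$, a short list of four-periodic cohomology rings [W1].

Later results use far smaller tori, but they either determine only part of the topology or need further hypotheses. Small tori constrain the Euler characteristic and the fixed point components [AK, KWW1, Ni, NW]. The rational cohomology of $M$ itself is known for $T^6$-actions if the odd Betti numbers are assumed to vanish [Ni]. It is also known for $T^9$-actions with a fixed point near which all isotropy groups have an odd number of components [KWW2].

In particular, it was not known whether the quadratic bound for the cohomogeneity can be made linear. We show that it can, and we lower the thresholds for all three measures. We assume nothing about Betti numbers or isotropy groups.

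**Definition.** A connected $m$-manifold is *standard* if both of the following hold.

1. Its rational cohomology ring is that of $S^m$, $\mathbb{CP}^{m/2}$ or $\mathbb{HP}^{m/4}$.
2. If it is a rational sphere of even dimension $m>0$, then it is an integral homology sphere.

Points and circles are standard.

**Theorem A.** *There is an $n_0$ with the following property. If $M$ is an orientable positively curved manifold of dimension $n\ge n_0$ and*
$$\dim\operatorname{Iso}(M)\ge n/7,$$
*then $M$ is standard. In particular, this holds if the cohomogeneity is at most $6n/7$.*

Theorem A follows from the next two results.

**Theorem B.** *There is a constant $C$ such that an orientable positively curved $n$-manifold is standard whenever a torus of dimension $d\ge 0.141\,n+C$ acts on it effectively and isometrically.*

**Theorem C.** *An orientable positively curved $n$-manifold is standard whenever a compact connected semisimple group of rank $r\ge 10\log_2(n+1)+20$ acts on it effectively and isometrically.*

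In all three theorems, if $n$ is even and $\chi(M)=2$, then $M$ is homeomorphic to $S^n$ by the theorems of Synge and Smale. In the other cases our conclusion is only rational, and so is weaker than what Wilking obtains under his stronger hypotheses. We have not computed $C$ or $n_0$, and we do not claim that $1/7$ is optimal.

**Method and credit.** The main tool extends an idea of Krishnan and Wiemeler [KW], who classified positively curved $10$-manifolds with $T^3$-symmetry. In their main case, the singular set and the cohomology in degrees at most $3$ are known. They determine the middle Betti numbers from Poincaré duality and the spectral sequence of the torus fibration. They then remove torsion by localizing at finite subgroups. Proposition 3.2 is a version of this argument for all $n$ and $d$. It needs the cohomology only up to degree $(n-d)/2$.

Finding involutions by coding theory and inducting over their fixed sets is Wilking's method [W1]. His Theorem 4.1 is a forerunner of the spherical case of Proposition 3.2. We replace his Elias-type coding bound by the bound of [MRRW], and we anchor the induction with a theorem of Kennard, Wiemeler and Wilking. The count of Weyl orbits in the proof of Theorem C is in the spirit of Hsiang's weight systems [Hs].

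## 2. Quoted results

Cohomology is rational unless stated otherwise. We write $M^K$ for a fixed set and $M^K_p$ for its component through $p$.

In (F1)–(F4), $M^n$ is orientable and positively curved, and $T$ is a torus acting isometrically.

**(F1)** (Berger, Sugahara; see [KWW1, Theorem 1.7].) There is a $T$-orbit of dimension at most one. If $n$ is even, there is a fixed point.

**(F2)** [KWW1, Theorem 1.8]. Each fixed point component of a subgroup of $T$ is $T$-invariant, orientable, totally geodesic and of even codimension.

**(F3)** [W1, Theorem 2.1]. The inclusion of a closed totally geodesic submanifold of codimension $k$ is $(n-2k+1)$-connected. Hence it induces isomorphisms on homology and cohomology in degrees at most $n-2k$, with any coefficients.

**(F4)** [KWW1, Theorems A and 3.5]. If $T$ is five-dimensional and acts effectively, each component $F$ of $M^T$ has the rational cohomology ring of a sphere or of a complex or quaternionic projective space. If $n$ is even, $\dim F>0$ and $\chi(F)\le2$, then $F$ is homeomorphic to a sphere. Thus $F$ is standard. Dividing by the kernel, the same holds for actions with finite kernel.

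In (F5) and (F6), $T$ is a $d$-torus acting smoothly on a manifold $X$. Let $\mathbb F$ be $\mathbb Q$ or a finite prime field $\mathbb F_\ell$, and put $R=H^*(BT;\mathbb F)=\mathbb F[t_1,\dots,t_d]$. The $R$-module $H_T^*(X;\mathbb F)$ is finitely generated.

**(F5)** (Localization; [tD, III.3].) Let $K\subset T$ be a closed subgroup, and let $\mathcal S\subset R$ be a multiplicative set of homogeneous elements. Suppose that for each $z\notin X^K$, some element of $\mathcal S$ restricts to zero in $H^*(B\operatorname{Stab}(z);\mathbb F)$. Then $H_T^*(X;\mathbb F)\to H_T^*(X^K;\mathbb F)$ becomes an isomorphism after inverting $\mathcal S$.

In particular, over $\mathbb Q$, restriction to $X^T$ has torsion kernel, and
$$\dim H^*(X^T)=\operatorname{rank}_R H_T^*(X)\le\dim H^*(X).$$

**(F6)** (Smith, Borel; [Bo].) If $X$ is a rational sphere, then $X^T$ is empty or a rational sphere of even codimension. Here a $0$-sphere consists of two points. If $X^T$ is empty, then
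$$\dim X+1=\sum_H(\dim X^H+1),$$
where $H$ runs over the codimension one subtori that have fixed points. The fixed set of $\mathbb Z_\ell$ on an $\mathbb F_\ell$-homology sphere is empty or an $\mathbb F_\ell$-homology sphere.

**(F7)** [MRRW]. Let $A(m,D)$ be the largest size of a binary code of length $m$ and minimum distance at least $D$. Let $h$ be the binary entropy function. For $0<\delta<1/2$,
$$\limsup_{m\to\infty}\frac1m\log_2A(m,\delta m)\le h\Big(\tfrac12-\sqrt{\delta(1-\delta)}\Big).$$
For $\delta=0.285$, the right side is less than $h(0.0486)<0.281$. Hence there is an $m_0$ such that every binary linear code of length $m\ge m_0$ and dimension at least $0.282m$ contains a nonzero word of weight at most $0.285m$.

For oriented $X$ we use the $R$-linear integral $\int_X:H_T^*(X)\to R$. An invariant oriented submanifold $N$ of codimension $k$ has a dual class $[N]\in H^k_T(X)$, which satisfies $\int_Xy[N]=\int_Ny$. This class restricts to zero off $N$. At a fixed point of $N$ it restricts, up to sign, to the product of the normal weights.

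## 3. Determining the middle cohomology

This section uses no curvature, and coefficients are in $\mathbb F$. Let a torus $T$ of dimension $d\ge1$ act smoothly on a connected oriented manifold $M^n$.

Call a graded subspace $V\subset H^*(M)$ *admissible* if the Poincaré pairing is nondegenerate on $V$ and $V$ lies in the image of $H_T^*(M)$. Choose a homogeneous basis $v_i$ of $V$ and homogeneous lifts $\tilde v_i\in H_T^*(M)$. Put
$$B=\sum_iR\,\tilde v_i,\qquad L=\Big\{y\in H_T^*(M):\int_My\,\tilde v_i=0\text{ for all }i\Big\}.$$

**Lemma 3.1.** *The module $B$ is free on the $\tilde v_i$, and $H_T^*(M)=B\oplus L$.*

*Proof.* The determinant of the matrix $\big(\int_M\tilde v_i\tilde v_j\big)$ is homogeneous of degree $\sum_i(2\deg v_i-n)$. This degree is zero, since $\dim V^j=\dim V^{n-j}$. The determinant therefore equals that of the Poincaré pairing on $V$, and so is a unit. Hence the map $y\mapsto(\int_My\tilde v_j)_j$ sends the $\tilde v_i$ to a basis of $R^{\dim V}$. Its kernel is $L$. ∎

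A *minimal subgroup* of $T$ will mean a circle if $\mathbb F=\mathbb Q$, and a subgroup of order $\ell$ if $\mathbb F=\mathbb F_\ell$.

**Proposition 3.2.** *Let $V$ be admissible. Suppose that*

* *(a) for every minimal subgroup $K$, the $R$-module $H_T^*(M^K)$ is free of rank $\dim V$;*
* *(b) $V^i=H^i(M)$ for all $i\le (n-d)/2$.*

*Then $V=H^*(M)$.*

*Proof.* We first show that $L$ is finite-dimensional over $\mathbb F$.

Let $0\ne\xi\in\overline{\mathbb F}^{\,d}$. Let $\mathcal S$ be the multiplicative set generated by the linear forms in $H^2(BT)$ that do not vanish at $\xi$. The forms that do vanish at $\xi$ lie in some hyperplane of $H^2(BT)$. That hyperplane is the kernel of restriction to some minimal subgroup $K$.

If $z\notin M^K$, some character of $T$ is trivial on $\operatorname{Stab}(z)$ and nontrivial on $K$. Its first Chern class lies in $\mathcal S$. By (F5),
$$\mathcal S^{-1}H_T^*(M)\cong\mathcal S^{-1}H_T^*(M^K).$$
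By (a), $H_T^*(M)$ has the same rank as $B$, so $L$ is a torsion module. It therefore maps to zero in the free module $H_T^*(M^K)$, and so $\mathcal S^{-1}L=0$.

Since $\xi$ was arbitrary, the annihilator of any $y\in L$ has no zero in $\overline{\mathbb F}^{\,d}\setminus\{0\}$. By the Nullstellensatz, $Ry$ is finite-dimensional. As $L$ is finitely generated, it is finite-dimensional too.

Now consider the Serre spectral sequence of the principal $T$-bundle $ET\times M\to ET\times_TM$. It converges to $H^*(M)$, and
$$E_2^{p,q}=H_T^p(M)\otimes\Lambda^q,\qquad \Lambda=H^*(T).$$
The differential $d_2$ is the Koszul differential of $t_1,\dots,t_d$. By Lemma 3.1,
$$E_3=\big(B/R^{>0}B\big)\oplus H(L\otimes\Lambda,d_2).$$
The first summand lies in the row $q=0$. The edge homomorphism maps it isomorphically onto $V$, so it injects into $E_\infty$. If $L=0$, we are done.

Suppose $L\neq0$, and let $a\le b$ be its lowest and highest nonzero degrees. The second summand of $E_3$ lies in the columns $a\le p\le b$. Two of its corners survive to $E_\infty$.

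* The group $E_3^{a,0}\cong V^a\oplus L^a$ receives no later differential, because $E_3^{p,q}=0$ when $p<a$ and $q>0$.
* The group $E_3^{b,d}=L^b\otimes\Lambda^d$ lies in the top row, so it receives no differential. Its outgoing differentials land in columns $p>b$. Only the first summand occurs there, and it injects into $E_\infty$. So these differentials vanish.

Put $\varepsilon(i)=\dim H^i(M)-\dim V^i$. We have shown that $\varepsilon(a)>0$ and $\varepsilon(b+d)>0$. Poincaré duality gives $\varepsilon(i)=\varepsilon(n-i)$. By (b), $\varepsilon(i)$ can be nonzero only for $(n-d)/2<i<(n+d)/2$. Therefore $b<(n-d)/2<a$, a contradiction. ∎

For $n=10$ and $d=3$, condition (b) concerns the degrees at most $3$. This is the range used in [KW].

## 4. Passing from a submanifold to the ambient manifold

**Lemma 4.1.** *Let $M^n$ be orientable and positively curved, with $n\ge12$. Let $N$ be a standard totally geodesic submanifold of even codimension $k$, where $0<k\le n/3$.*

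*(a) One of the following two cases holds.*

* *(S) $N$ is a rational sphere. In this case put $V=H^0(M)\oplus H^n(M)$.*
* *(P) There are $q\in\{2,4\}$ dividing $n$ and $x\in H^q(M)$ such that $x^{n/q}\ne0$ and $x|_N$ generates $H^*(N)$. In this case let $V$ be the span of the powers of $x$.*

*In both cases $V^i=H^i(M)$ for $i\le n-2k$. The case, and the class $x$ up to a scalar, do not depend on $N$.*

*(b) Suppose that $M$ also contains a connected orientable totally geodesic submanifold $N'$ of codimension $k'$, with $0<k'\le n/4$ and $2k'\le n-2k$. Then $M$ is standard. In particular, $M$ is standard if $k\le n/4$.*

*Proof.* (a) By (F3), $H^i(M)\cong H^i(N)$ for $i\le n-2k$, and $4\le n-2k<\dim N$. This settles case (S). It also shows that $H^2(M)$ and $H^4(M)$ determine the case.

If $N$ is not a rational sphere, lift the generator of $H^*(N)$ to $x\in H^q(M)$. The powers of $x$ span $H^i(M)$ for $i\le n-2k$. Let $e\in H^k(M)$ be dual to $N$. Then $e\,x^{(n-k)/q}\ne0$. Since $k\le n-2k$, the class $e$ is a multiple of a power of $x$. Hence $q$ divides $n$, and $x^{n/q}\neq0$.

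(b) We use Wilking's periodicity argument. Let $e'\in H^{k'}(M)=V^{k'}$ be dual to $N'$. Up to sign, multiplication by $e'$ is the composition
$$H^{j-k'}(M)\to H^{j-k'}(N')\cong H_{n-j}(N')\to H_{n-j}(M)\cong H^j(M).$$
For $2k'\le j\le n/2$, both arrows are onto by (F3). For $j<2k'$, we already know that $V^j=H^j(M)$. Since $V$ is a subring, induction gives $V^j=H^j(M)$ for all $j\le n/2$. Poincaré duality then gives $V=H^*(M)$.

If $n$ is even and we are in case (S), then $N$ is an integral homology sphere. The same argument then works over every $\mathbb F_\ell$, so $M$ is an integral homology sphere. For the last assertion, take $N'=N$. ∎

## 5. Proof of Theorem B

Put $C=\max\{2m_0+1,\,560\}$, with $m_0$ as in (F7). Let $T$ be the given torus, of dimension $d\ge0.141n+C$. Its principal orbits have dimension $d$, so $n\ge d\ge C$. We argue by induction on $n$. The statement is vacuous for $n<C$.

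Let $Q\ne M$ be a fixed point component of a subgroup of $T$. Write $J_Q$ for the identity component of the kernel of the action on $Q$. A torus of dimension $d-\dim J_Q$ acts effectively on $Q$. So the induction hypothesis applies to $Q$ whenever $\dim J_Q\le0.141\operatorname{codim}Q$. Since $0.141\cdot29>4$, we obtain:

**(I)** *$Q$ is standard if $\dim J_Q=0$, or if $\dim J_Q\le4$ and $\operatorname{codim}Q>28$.*

By (F4) and Lemma 4.1(b), we may also assume:

**(II)** *No five-dimensional subtorus has a fixed point component of codimension at most $n/4$.*

### Step 1. Large standard submanifolds

**Claim.** *Let $H\subset T$ be a subtorus of codimension at most two, and let $p\in M^H$. Then $M^H_p$ lies in a standard, $T$-invariant, totally geodesic submanifold $N$ of even codimension $k$, with $0<k\le0.285n$.*

Call a circle $K\subset T$ *small* if it fixes $p$ and $\operatorname{codim}M^K_p\le28$. Five small circles with independent Lie algebras would generate a five-torus with a fixed point component of codimension at most $140\le n/4$. This is excluded by (II). So the torus $A$ generated by all small circles is generated by at most four of them. Let $U\subset T_pM$ be the orthogonal complement of $(T_pM)^A$. It is $H$-invariant, and its dimension is even and at most $112$.

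Decompose $T_pM$ into $m=\lfloor n/2\rfloor$ planes invariant under $H$, together with a fixed line if $n$ is odd. Do this so that $U$ is a sum of planes. The elements of $H$ of order at most two act faithfully on $T_pM$, by a sign on each plane. Those acting trivially on $U$ therefore form a binary linear code of length $m\ge m_0$. Its dimension is at least
$$d-2-56\ge0.141n\ge0.282m.$$
By (F7), there is an involution $\iota\in H$, acting trivially on $U$, such that $Q=M_p^\iota$ has codimension at most $0.285n$. Clearly $M^H_p\subset Q\ne M$.

If $\dim J_Q\ge5$, let $N\supset Q$ be the fixed point component of a five-dimensional subtorus of $J_Q$. It is standard by (F4).

If $\dim J_Q\le4$, take $N=Q$. We check that (I) applies. Otherwise $\operatorname{codim}Q\le28$ and $J_Q$ contains a circle $K$. This circle is small, so it acts trivially on $U^\perp$. It also acts trivially on $U\subset T_pQ$. This contradicts effectiveness, and the claim is proved.

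By (F1), there is a pair $(H,p)$ as in the claim. So Lemma 4.1(a) applies. We are in case (S) or case (P), and
$$V^i=H^i(M)\qquad\text{for } i\le0.43n.\tag{1}$$
For every subtorus $H$ of codimension at most one,
$$(n-\dim H)/2\le0.4295n<0.43n.\tag{2}$$
Thus condition (b) of Proposition 3.2 holds for such subtori.

### Step 2. Fixed sets of circles

By Step 1 and Lemma 4.1(b), we may assume:

**(III)** *Every fixed point component of a nontrivial subgroup of $T$ has codimension greater than $28$.*

It follows that *every fixed point component $Q$ of every circle $K\subset T$ is standard.* If $\dim J_Q\le4$, this follows from (I). Otherwise $Q$ is a fixed point component of a five-torus lying between $K$ and $J_Q$, and (F4) applies.

### Step 3. Case (P)

Here $n$ is even. Since $H^1(M)=H^3(M)=0$, the spectral sequence of the Borel fibration shows that $x$ lifts to a class $\tilde x\in H_T^q(M)$. So $V$ is admissible. Define $B$ and $L$ using the lifts $1,\tilde x,\dots,\tilde x^{n/q}$. The same spectral sequence and (1) show that $H^i_T(M)=B^i$ for $i\le0.43n$.

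We show that $L$ restricts to zero on $M^T$. Given $p\in M^T$, choose $N\supset M_p^T$ as in Step 1, of codimension $k$. Then $[N]\in B^k$, so $[N]$ is an $R$-linear combination of the $\tilde x^i$ with $qi\le k$. Hence, for $y\in L$ and $0\le qj\le n-k$,
$$\int_Ny\,\tilde x^j=\int_My\,\tilde x^j\,[N]=0.$$
By Lemma 4.1(a) and the Leray–Hirsch theorem, these classes $\tilde x^j|_N$ form an $R$-basis of $H_T^*(N)$. Lemma 3.1, applied to $N$, now gives $y|_N=0$. In particular, $y$ vanishes on $M^T_p$.

By (F5), $L$ is a torsion module, and so $\dim H^*(M^T)=\dim V$. For each circle $K$, Step 2 shows that $M^K$ has no odd cohomology. So $H_T^*(M^K)$ is free, of rank $\dim H^*(M^T)=\dim V$. Proposition 3.2 gives $H^*(M)=V$, and $M$ is standard.

### Step 4. Case (S) with rational coefficients

Let $H\subset T$ be a subtorus of codimension at most two with a fixed point $p$. We first show that
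$$M^H\text{ is a rational sphere.}\tag{3}$$

Choose $N$ as in Step 1. It is a rational sphere by Lemma 4.1(a). Since $H^i(M)=0$ for $0<i\le k$, the class $[N]\in H_H^k(M)$ is the pullback of some $f\in H^k(BH)$. The normal weights of $N$ at $p$ are nonzero, because $N\supset M^H_p$. Hence $f\neq0$. Thus $[N]$ is nonzero at every point of $M^H$, which forces $M^H\subset N$. Now (F6) gives (3).

*Suppose $n$ is even.* Take $H=T$. For every circle $K$, the set $M^K$ has no odd cohomology, so $H_H^*(M^K)$ is free.

*Suppose $n$ is odd.* Take for $H$ a subtorus of codimension at most one that has a fixed point. Let $K\subset H$ be a circle. We claim that $M^K$ is connected.

Given two components of $M^K$, use (F1) to choose points $p_1,p_2$ in them whose $T$-orbits have dimension at most one. The identity component $H'$ of $\operatorname{Stab}(p_1)\cap\operatorname{Stab}(p_2)$ contains $K$ and has codimension at most two in $T$. By (3), $M^{H'}$ is an odd-dimensional rational sphere, so it is connected. It contains $p_1$ and $p_2$ and lies in $M^K$. This proves the claim.

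By Step 2, $M^K$ is therefore a rational sphere. It contains an $H$-fixed point, so $H_H^*(M^K)$ is free.

In both parities, this free module has rank $\dim H^*(M^H)=2$, by (3). The space $V=H^0(M)\oplus H^n(M)$ is admissible for $H$, since a basis lifts to $1$ and the dual class of a fixed point. Proposition 3.2, applied to $H$, shows that $M$ is a rational sphere.

### Step 5. Removing torsion when $n$ is even

It remains to treat the case where $M$ is a rational sphere of even dimension. Fix a prime $\ell$, and let $K\subset T$ have order $\ell$. We claim that $M^K$ is an even-dimensional $\mathbb F_\ell$-homology sphere.

If $M^K$ is finite, it equals $M^T$ and consists of two points. Otherwise let $Q$ be a component of positive dimension. By (F1), $Q^T$ is a nonempty union of components of the rational sphere $M^T$. It is not a single point: if it were, the Atiyah–Bott–Berline–Vergne formula would give $\int_Q1\ne0$. Hence $Q^T=M^T$. Every component of $M^K$ meets $M^T$, so $M^K=Q$. Also $\chi(Q)=\chi(M^T)=2$.

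If $\dim J_Q\le4$, then $Q$ is standard by (I) and (III), so it is an integral homology sphere. Otherwise choose a five-dimensional subtorus $J\subset J_Q$. By (F6), $M^J\supset Q$ is a rational sphere of positive even dimension. By (F4), it is an integral homology sphere. So $Q=(M^J)^K$ is an $\mathbb F_\ell$-homology sphere by (F6). This proves the claim.

Consequently $H_T^*(M^K;\mathbb F_\ell)$ is free of rank two for every such $K$.

The submanifold $N$ of Step 1 is a standard even-dimensional rational sphere, hence an integral homology sphere. By (F3), $H^i(M;\mathbb F_\ell)=0$ for $0<i\le0.43n$. In view of (2), Proposition 3.2 applies over $\mathbb F_\ell$ with $V=H^0\oplus H^n$. It shows that $M$ is an $\mathbb F_\ell$-homology sphere. Since $\ell$ was arbitrary, $M$ is an integral homology sphere. This completes the induction. ∎

## 6. Proof of Theorem C

Put $\lambda=\log_2(n+1)$. A maximal torus acts effectively, so $n\ge r\ge10\lambda+20$. This forces $n\ge64$.

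A Dynkin diagram is a forest, so it has $s\ge r/2\ge5\lambda+10$ pairwise nonadjacent vertices. The corresponding rank one subgroups commute. They give an isometric action of $SU(2)^s$ on $M$ with finite kernel.

By (F1), the maximal torus of the last six factors contains a five-torus with a fixed point. Let $P$ be a component of the fixed set of this five-torus. It is standard by (F4), and it is preserved by the first $t=s-6$ factors.

Let $T=S_1\times\dots\times S_t$ be the maximal torus of these factors. Their Weyl group $W=\{\pm1\}^t$ acts on the weight lattice $\mathbb Z^t$ by changing signs of coordinates. For $I\subset\{1,\dots,t\}$, put $T_I=\prod_{i\in I}S_i$.

**Lemma 6.1.** *There are a set $I$ with $|I|\ge t-\lambda$ and a point $p\in M^{T_I}$ such that the multiset of weights of $T_I$ on $T_pM\otimes\mathbb C$ is invariant under all sign changes of $\mathbb Z^I$.*

*Proof.* *Suppose $n$ is even.* The set $P^T$ is nonempty by (F1). By (F5), it has at most $\dim H^*(P)\le n+1$ components. The group $W$ permutes them.

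The stabilizer $W_F$ of a component $F$ is therefore a subspace of $W\cong\mathbb F_2^t$ of dimension at least $t-\lambda$. Choose a set $I$ of coordinates such that the projection $W_F\to\{\pm1\}^I$ is an isomorphism. The weights of $T$ on $T_pM\otimes\mathbb C$ are independent of $p\in F$, so they are $W_F$-invariant. Their restrictions to $T_I$ have the required invariance.

*Suppose $n$ is odd.* Then $P$ is an odd-dimensional rational sphere. It suffices to find $I$ with $|I|\ge t-\lambda$ and $P^{T_I}\ne\emptyset$. Indeed, $P^{T_I}$ is then connected by (F6). It is preserved by $\{\pm1\}^I$, and the weights are constant along it.

If $P^T\ne\emptyset$, take $I=\{1,\dots,t\}$. Otherwise consider the codimension one subtori with fixed points in $P$. Each contributes at least two to the sum in (F6), so their number lies between $1$ and $(n+1)/2$. The group $W$ permutes them.

Write one of them as $\ker\omega$, where $\omega\in\mathbb Z^t$ is primitive and has $u$ nonzero coordinates. The $W$-orbit of this subtorus has $2^{u-1}$ elements, so $u\le\lambda$. Let $I$ be the set of zero coordinates of $\omega$. Then $|I|\ge t-\lambda$ and $T_I\subset\ker\omega$, as required. ∎

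Take $I$ and $p$ as in the lemma. Then $|I|\ge4\lambda+4$. There are $n$ weights, counted with multiplicity. A weight with $u$ nonzero coordinates has $2^u$ distinct images under sign changes. So *every weight has at most $\lambda$ nonzero coordinates.*

For $J\subset I$, put $N_J=M_p^{T_J}$. Its dimension is the number of weights that vanish in all coordinates of $J$. Counting the nonzero coordinates of these weights gives
$$\sum_{i\in I\setminus J}\big(\dim N_J-\dim N_{J\cup\{i\}}\big)\le\lambda\dim N_J.$$
If $|J|\le4$, the sum has at least $4\lambda$ terms. So one term is at most $\frac14\dim N_J$.

Starting from $J=\emptyset$ and adding one such index at a time, we obtain a chain
$$M=N_0\supset N_1\supset\dots\supset N_5,\qquad \dim N_{i+1}\ge\tfrac34\dim N_i.$$
By (F2), these submanifolds are orientable, totally geodesic and of even codimension. Their dimensions are at least $(3/4)^5\cdot64>12$.

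The manifold $N_5$ is a fixed point component of a five-torus acting on $M$ with finite kernel. So it is standard by (F4). If $N_{i+1}$ is standard, then so is $N_i$: either the two are equal, or Lemma 4.1(b) applies. Hence $M$ is standard. ∎

## 7. Proof of Theorem A

Write the Lie algebra of $\operatorname{Iso}(M)$ as $\mathfrak z\oplus\mathfrak s$, with $\mathfrak z$ abelian and $\mathfrak s$ semisimple. By the classification, a compact simple Lie algebra of rank $\rho$ has dimension at most $4\rho^2$. Hence $\dim\mathfrak s\le4(\operatorname{rank}\mathfrak s)^2$.

Suppose $M$ is not standard. Theorem B bounds $\dim\mathfrak z$, and Theorem C bounds $\operatorname{rank}\mathfrak s$. Together they give
$$\dim\operatorname{Iso}(M)<0.141\,n+C+\big(20\log_2(n+1)+40\big)^2.$$
Since $0.141<1/7$, the right side is less than $n/7$ for all large $n$. This proves the first assertion.

If the cohomogeneity is at most $6n/7$, a principal orbit has dimension at least $n/7$, and so does $\operatorname{Iso}(M)$. ∎
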